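\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Poncelet maps and the Barker--Larman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barker and Larman asked whether a convex body is determined by the volumes of its sections by the hyperplanes tangent to a fixed interior ball. We show that the answer is negative in every dimension $n\ge2$, even for smooth centrally symmetric bodies of positive curvature.

In the plane, the two bodies are deformations of a curve that has a Poncelet porism. In higher dimensions, they are bodies of revolution close to a ball. In both cases, the proof compares the Poncelet maps of the two bodies. It also applies in the spherical space and, if the interior ball is not too large, in the hyperbolic space.
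\end{abstract}

\tableofcontents

\section{Introduction}

Newton's proof that a shell bounded by concentric homothetic ellipsoids exerts no force in its cavity rests on one geometric fact: {\it a line that crosses the cavity meets the shell in two segments of the same length.}

Now let two convex curves cross each other, so that the shell between them has parts of two signs. If a line meets this shell in two equal segments of opposite signs, then the two curves cut equal chords on it. Can this happen for all the tangent lines of a circle?

This is the planar case of a question of J.~A.~Barker and D.~G.~Larman \cite{BL}: {\it let two convex bodies in $\R^n$ contain a ball $B$ in their interiors, and let every hyperplane tangent to $B$ cut them in sections of equal volume. Must the bodies coincide?}

Several special cases have a positive answer. Barker and Larman proved uniqueness in the plane when one of the bodies is a disc concentric with $B$, and also for sections of codimension greater than one. Polygons were treated by G.~Xiong, Y.-W.~Ma, and W.-S.~Cheung \cite{XMC}, and polytopes by V.~Yaskin \cite{Ya}. Yaskin and N.~Zhang \cite{YZ} showed that, in the plane, the tangents to two discs suffice if neither disc contains the other. Characterizations of balls by such data are studied in \cite{KO,HR}, and J.~Haddad \cite{Ha} recently gave an approximate counterexample in dimension four. To our knowledge, the question itself has remained open in all dimensions.

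We answer it in the negative: {\it for every $n\ge2$, there are two distinct convex bodies, with $C^\infty$ boundaries of positive curvature and symmetric about the center of $B$, whose sections by each hyperplane tangent to $B$ have equal volumes.}

Our planar construction borrows the idea of a canonical coordinate from the approach of I.~Izmestiev and S.~Tabachnikov \cite{IT} to Ivory's Lemma. They deduce an equality of lengths from dynamics on the lines tangent to a conic: in a canonical coordinate, confocal ellipses act on these lines by shifts, and so closed polygons come in Poncelet families. In our setting, a Poncelet family of quadrilaterals provides a deformation that preserves the tangent chords to first order. To correct the higher orders, we play the Poncelet maps of the two bodies against each other. Unlike the confocal shifts, these maps do not commute, and one of them followed by the inverse of the other can be made to stretch. This removes the small divisors from the problem.

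In Section \ref{sec:setting}, we write the problem as an equation for a pair of nearby bodies. As in \cite{IT}, the three geometries of constant curvature are treated together.

Section \ref{sec:solving} contains the analysis. It combines the smoothing effect of expanding maps, familiar from the work of A.~Lasota and J.~Yorke \cite{LY}, with the Nash--Moser iteration in the form given by X.~Saint Raymond \cite{SR}.

Section \ref{sec:plane} concerns the plane (Theorem \ref{thm:plane}), and Section \ref{sec:high} the dimensions $n\ge3$ (Theorem \ref{thm:high}). In the latter case, the first-order deformation comes from a zero of a Gegenbauer polynomial, a phenomenon described by R.~Schneider \cite{Sch}. Bodies of revolution have supplied counterexamples to other uniqueness problems for sections, see \cite{GRYZ,NRZ}.

\section{Sections and Poncelet maps} \label{sec:setting}

\subsection{The section function}

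Let $B$ be a ball with center $O$ and radius $\rho$ in $\R^n$, $\Sph^n$, or $\HH^n$. We assume throughout that
\begin{equation} \label{radius}
\rho<\pi/2\ \text{ in }\Sph^n,\qquad \tanh\rho<1/\sqrt n\ \text{ in }\HH^n.
\end{equation}
In the curved cases, we pass to the projective model centered at $O$. This preserves hyperplanes, directions from $O$, convexity, and nondegeneracy of the second fundamental form. After a dilation, $B$ is the unit ball, and its tangent hyperplanes are $H_\xi=\{x\cdot\xi=1\}$, $\xi\in \Sph^{n-1}$.

Write the radial function of a body containing $B$ as $1/\cos\alpha(v)$, $v\in\Sph^{n-1}$. We call $\alpha$ the \emph{angle function}. The ray in direction $v$ meets $H_\xi$ inside the body if and only if the angle between $v$ and $\xi$ is at most $\alpha(v)$. Our angle functions will be $C^2$-close to the constant
$$
\alpha_*=\arccos(1/\sqrt n).
$$
Thus the bodies are close to the ball of radius $\sqrt n$, and they are convex, with positive curvature. By (\ref{radius}), this ball lies inside the model.

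Let $|\Sph^{n-2}|\,\Gamma(t)$ be the volume of the part of $H_\xi$ seen from $O$ at an angle at most $t$ from $\xi$. The function $\Gamma$ is smooth, and $\Gamma'>0$ near $\alpha_*$. For $n=2$, it is given in the three geometries by
$$
\Gamma=\rho\tan t,\qquad \tan\Gamma=\sin\rho\,\tan t,\qquad \tanh\Gamma=\sinh\rho\,\tan t,
$$
and in each case $\Gamma''(\pi/4)>0$.

The volume of the section by $H_\xi$ equals
\begin{equation} \label{V}
V(\alpha)(\xi)=\int\Gamma(r)\,d\omega,\qquad r=\alpha(\xi\cos r+\omega\sin r),
\end{equation}
where $\omega$ runs over the unit vectors orthogonal to $\xi$. The second equation determines $r$ because $|\nabla\alpha|<1$.

Denote by $M_t\nu(v)$ the mean of a function $\nu$ over the points of $\Sph^{n-1}$ at distance $t$ from $v$.

\begin{lemma} \label{lem:dual}
For every smooth function $\nu$,
$$
\int V(\alpha)\,\nu\,d\xi=|\Sph^{n-2}|\int_{\Sph^{n-1}}\int_0^{\alpha(v)}\Gamma'(t)\,M_t\nu(v)\,dt\,dv .
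$$
\end{lemma}

\begin{proof}
Write $\Gamma(r)$ as the integral of $\Gamma'(t)$ over those $t\geq 0$ for which $t\le\alpha(v)$, where $v=\xi\cos t+\omega\sin t$. For fixed $t$, use the invariance of the measure $d\xi\,d\omega$ under the geodesic flow to take $v$ as the base point.
\end{proof}

\subsection{The Poncelet map} \label{sec:ponc}

Let $n=2$, or consider a meridian section of a body of revolution. Use the polar angle $s$ for the boundary points, and $\theta$ for the tangency points on the circle. The two tangents from the boundary point $s$ touch the circle at $s\mp\alpha(s)$. The \emph{Poncelet map} takes one of them to the other:
$$
T:\ s-\alpha(s)\mapsto s+\alpha(s).
$$
A variation $\varphi$ of $\alpha$ causes the variation
\begin{equation} \label{varT}
\dot T(\theta)=2\varphi(s)\,\frac{ds}{d\theta},\qquad \theta=s-\alpha(s).
\end{equation}

For $n=2$, the tangency point divides a chord into a forward and a backward part:
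\begin{equation} \label{chord}
V(\alpha)(\theta)=\Gamma\Big(\frac{T\theta-\theta}2\Big)+\Gamma\Big(\frac{\theta-T^{-1}\theta}2\Big).
\end{equation}
Let $g$ be the push-forward of the 1-form $\Gamma'(\alpha)\varphi\,ds$ by the map $s\mapsto s-\alpha(s)$. Then Lemma \ref{lem:dual} gives
\begin{equation} \label{DVplane}
(DV(\alpha)\varphi)\,d\theta=g+T_*g,
\end{equation}
where $T_*$ is the push-forward by $T$.

\subsection{The equation for a pair of bodies} \label{sec:pair}

Suppose that $DV(\alpha_0)b=0$ for some angle function $\alpha_0$ and some $b\ne0$. We look for two bodies with the angle functions
$$
\alpha_\pm=\alpha_0+a\pm\eta(b+\beta),
$$
where $\eta>0$ is a small parameter and $w=(a,\beta)$ is a small unknown. Their Poncelet maps are denoted by $T_\pm$. We need to solve the equation $P(w,\eta)=0$, where
\begin{equation} \label{P}
P(w,\eta)=\frac{V(\alpha_+)-V(\alpha_-)}{2\eta}=\frac12\int_{-1}^1DV\big(\alpha_0+a+t\eta(b+\beta)\big)(b+\beta)\,dt.
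\end{equation}
The second expression is smooth at $\eta=0$, and $P(0,0)=0$.

Let $\Lambda$ be the derivative of $P$ with respect to $w$ at $(w,\eta)$, and let $\Lambda_0$ be its value at $(0,0)$:
$$
\Lambda_0(\dot a,\dot\beta)=DV(\alpha_0)\dot\beta+D^2V(\alpha_0)(b,\dot a).
$$
Differentiating the formula of Lemma \ref{lem:dual} once and twice, we see that a distribution $\nu$ which annihilates the image of $\Lambda_0$ satisfies
\begin{equation} \label{coker}
M_t\nu(v)=0,\qquad b(v)\,\partial_tM_t\nu(v)=0\qquad\text{at }\ t=\alpha_0(v).
\end{equation}
These expressions make sense for distributions if $n=2$ or if $\alpha_0$ is constant, the two cases that we need.

For $\eta>0$, the bodies can be varied independently. Given variations $\varphi_\pm$ of $\alpha_\pm$, set
\begin{equation} \label{convert}
\dot w=\Big(\frac{\varphi_++\varphi_-}2,\frac{\varphi_+-\varphi_-}{2\eta}\Big);\quad\text{then}\quad
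\Lambda\dot w=\frac{DV(\alpha_+)\varphi_+-DV(\alpha_-)\varphi_-}{2\eta}.
\end{equation}

\section{Solving the equation} \label{sec:solving}

\subsection{Conventions} \label{sec:conv}

The unknown $w$ belongs to a space $\mathcal E$, and $P$ takes values in a space $\mathcal F$. Both consist of smooth functions with prescribed symmetries. Both carry Sobolev norms $\|\cdot\|_p$, $p=0,1,\dots$, obtained by weighting the coefficients of an eigenfunction expansion by $(1+\text{frequency})^p$. We write $\Pi_t$ for the orthogonal projection to the frequencies not exceeding $t$.

All estimates are asserted for $\|w\|_d\le\delta$ and $0<\eta\le\delta$. The integer $d$ will be increased, and $\delta$ decreased, finitely many times. The constants $C_p$ are independent of $w$ and $\eta$, and the constants written as $C$ are also independent of $p$. A family of linear operators $A=A(w,\eta)$ is \emph{tame} if
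$$
\|Ae\|_p\le C_p\big(\|e\|_{p+d}+\|w\|_{p+d}\|e\|_d\big)\quad\text{for all }p.
$$
For the terms of lower order, we use the abbreviation
$$
\{e\}_p=\|e\|_{p-1}+\|w\|_{p+d}\|e\|_0,\qquad p\ge2.
$$
By interpolation,
\begin{equation} \label{interp}
\|e\|_{p-1-j}\,(1+\|w\|_{d+j})\le C_p\{e\}_p,\qquad 0\le j\le p-1.
\end{equation}

We use the standard estimates for products, compositions, and inverse maps, see \cite[Part II]{Ham}. The maps (\ref{V}) and (\ref{P}) are built from these operations and integration. Hence $\Lambda$ is tame,
\begin{equation} \label{Ptame}
\|P(w,\eta)\|_p\le C_p(1+\|w\|_{p+d}),\qquad \|D_w^2P(\dot w,\dot w)\|_0\le C\|\dot w\|_d^2,
\end{equation}
and, for fixed $p$ and smooth $\dot w$, one has $\|\Lambda\dot w-\Lambda_0\dot w\|_p\to0$ as $\|w\|_{p+d}+\eta\to0$.

The division by $\eta$ in (\ref{convert}) will do no harm, for the following reason. We shall always have $\varphi_\pm=A_\pm\Psi$, where the operators $A_\pm$ consist of multiplications and changes of variable, depend smoothly on $\eta$, and coincide at $\eta=0$. Then $(A_+-A_-)/\eta$ is an average of derivatives with respect to $\eta$, so the operator $\Psi\mapsto\dot w$ is tame.

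\subsection{Stretching}

A map such as $T_-^{-1}T_+$ is $\eta$-close to the identity, and about $1/\eta$ of its iterations imitate the flow of a vector field. Where this flow stretches, it reduces the high derivatives of a 1-form.

\begin{lemma} \label{lem:stretch}
Let $\sigma=\id+\eta h$ be a diffeomorphism of a circle depending on $(w,\eta)$. Assume that $\|h\|_{C^p}\le C_p(1+\|w\|_{p+d})$, and that $h\to h_0$ in $C^1$ as $\|w\|_d+\eta\to0$. Let $J$ be a compact set on which $h_0'>0$, or on which $h_0'<0$, and let $U$ be a neighborhood of $J$.

Then there is $q<1$ with the following property. With every smooth 1-form $F$ supported in $J$ one can associate, linearly, 1-forms $\Phi$ and $\widetilde F$ supported in $U$, so that
\begin{gather}
\Phi-\sigma_*\Phi=F-\widetilde F, \label{tele}\\
\|\eta\Phi\|_p+\|\widetilde F\|_p\le C_p\big(\|F\|_p+\|w\|_{p+d}\|F\|_0\big), \label{bound}\\
\|\widetilde F\|_p\le Cq^p\|F\|_p+C_p\{F\}_p. \label{contr}
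\end{gather}
\end{lemma}

\begin{proof}
Fix a small $\tau>0$, and let $N=\lfloor\tau/\eta\rfloor$. If $h_0'>0$ on $J$, put
$$
W=\sigma^N,\qquad \Phi=\sum_{j=0}^{N-1}\sigma^j_*F.
$$
If $h_0'<0$, put $W=\sigma^{-N}$ and $\Phi=-\sum_{j=1}^N\sigma_*^{-j}F$. In both cases (\ref{tele}) holds with $\widetilde F=W_*F$.

The iterates of $J$ involved stay within distance $C\tau$ of $J$. For small $\tau$ and $\delta$, they lie in a part of $U$ where $h'$ keeps its sign and $|h'|\ge c>0$. The chain rule gives $W'\ge e^{c\tau/2}=:q^{-1}$ on $J$.

The maps $\sigma^j$, $|j|\le N$, are uniformly bounded in $C^1$. From $\sigma^{j+1}=\sigma^j+\eta\,h\circ\sigma^j$ and the estimate for compositions, we get
$$
\|\sigma^{j+1}-\id\|_{C^p}\le(1+C_p\eta)\|\sigma^j-\id\|_{C^p}+C_p\eta\,(1+\|w\|_{p+d}),
$$
and likewise for $\sigma^{-1}$. Since $N\eta\le\tau$, it follows that $\|\sigma^j-\id\|_{C^p}\le C_p(1+\|w\|_{p+d})$ for $|j|\le N$.

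Let $Y$ be one of these maps, and write $F=f\,dx$. The $p$-th derivative of $(f\circ Y)Y'$ is the sum of $(f^{(p)}\circ Y)(Y')^{p+1}$ and of terms containing at most $p-1$ derivatives of $f$. By (\ref{interp}), the latter are bounded in $L^2$ by $C_p\{F\}_p$. Summing over the iterates, we obtain (\ref{bound}); the cases $p=0,1$ are immediate. For $Y=W^{-1}$, the leading term has the $L^2$-norm at most $q^p\|f^{(p)}\|_{L^2}$, which proves (\ref{contr}).
\end{proof}

\subsection{From an approximate inverse to a solution}

\begin{lemma} \label{lem:solve}
Let $P$ be as in Section \ref{sec:conv}, with $P(0,0)=0$. Assume that
\begin{enumerate}
\item[(a)] the image of $\Lambda_0$ is dense in $\mathcal F$;
\item[(b)] there are $q<1$ and a tame family $R:\mathcal F\to\mathcal E$ such that
$$
\|e-\Lambda Re\|_p\le Cq^p\|e\|_p+C_p\{e\}_p\quad\text{for all }p\ge2.
$$
\end{enumerate}
Then, for every sufficiently small $\eta>0$, the equation $P(w,\eta)=0$ has a smooth solution, and this solution tends to zero in $C^2$ as $\eta\to0$.
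\end{lemma}

\begin{proof}
First, we construct a tame right inverse of $\Lambda$. Let $E=1-\Lambda R$, and choose $r\geq2$ with $Cq^r\le1/8$. Assume that $\|w\|_{r+d}\le1$. Since $\|(1-\Pi_t)e\|_{r-1}\le t^{-1}\|e\|_r$, we can fix $t$ so large that $\Pi=\Pi_t$ satisfies
$$
\|E(1-\Pi)e\|_r\le\tfrac14\|e\|_r.
$$
The image of $\Pi$ is finite-dimensional. By (a), there is a linear map $R_1$ from this image to $\mathcal E$ with $\|(1-\Lambda_0R_1)\Pi e\|_r\le\frac18\|e\|_r$. If $\|w\|_{r+d}$ and $\eta$ are small, the same holds for $\Lambda$ with the constant $\frac14$. We have
$$
\Lambda\big(R(1-\Pi)+R_1\Pi\big)=1-E_1,\qquad E_1=E(1-\Pi)+(1-\Lambda R_1)\Pi,
$$
and
$$
\|E_1e\|_r\le\tfrac12\|e\|_r,\qquad \|E_1e\|_p\le\tfrac18\|e\|_p+C_p\{e\}_p\quad(p\ge r).
$$
Let $\Sigma_p$ be a partial sum of the series $\sum_j\|E_1^je\|_p$. Then $\Sigma_r\le2\|e\|_r$, and
$$
\tfrac78\Sigma_p\le\|e\|_p+C_p\big(\Sigma_{p-1}+\|w\|_{p+d}\Sigma_r\big)\quad(p>r).
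$$
By induction, $\Sigma_p\le C_p(\|e\|_p+\|w\|_{p+d}\|e\|_r)$. Therefore the Neumann series converges in all norms, and $Q=(R(1-\Pi)+R_1\Pi)(1-E_1)^{-1}$ is a tame right inverse of $\Lambda$.

Now we run the iteration of \cite{SR}; we repeat the argument to show that it is uniform in $\eta$. Increase $d$ to serve for $Q$ as well, and work in the ball $\|w\|_{2d}\le\delta$. As $\eta\to0$, we have $\|P(0,\eta)\|_0\to0$, so we can choose $t_0\to\infty$ with $\|P(0,\eta)\|_0\le1/t_0$. Omitting $\eta$ from the notation, put
$$
w_0=0,\quad z_j=-Q(w_j)P(w_j),\quad w_{j+1}=w_j+\Pi_{t_j}z_j,\quad t_{j+1}=t_j^{5/4}.
$$
While the iterates stay in the ball, (\ref{Ptame}) gives $\|z_j\|_p\le C_p(1+\|w_j\|_{p+2d})$, and hence
$$
1+\|w_{j+1}\|_{p+2d}\le C_p\,t_j^{2d}\,(1+\|w_j\|_{p+2d}).
$$
Since $t_0\cdots t_{j-1}\le t_j^4$, we obtain
\begin{equation} \label{growth}
\|P(w_j)\|_p+\|z_j\|_p\le C_p\,t_j^{9d}\quad\text{for all }p,
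\end{equation}
with constants independent of $j$ and of $t_0\ge2$.

Suppose that $\|P(w_j)\|_0\le1/t_j$. Interpolating with (\ref{growth}) for large $p$, we get $\|z_j\|_0\le C\|P(w_j)\|_d\le Ct_j^{-0.95}$. A second interpolation gives
\begin{equation} \label{small}
\|z_j\|_p\le C_p\,t_j^{-0.9}\quad\text{for all }p.
\end{equation}
For large $t_0$, this keeps $w_{j+1}$ in the ball. By Taylor's formula,
$$
\|P(w_{j+1})\|_0\le C\|(1-\Pi_{t_j})z_j\|_d+C\|z_j\|_d^2\le Ct_j^{-1.8}\le1/t_{j+1}.
$$
Thus the induction continues. By (\ref{small}), the sequence $w_j$ converges in all norms to a solution, and this solution tends to zero as $t_0\to\infty$.
\end{proof}

\section{In the plane} \label{sec:plane}

\subsection{A Poncelet family of quadrilaterals} \label{sec:family}

Consider a square circumscribed about the unit circle. Move two opposite vertices slightly outward and the other two inward, by the same amount. To first order, the lengths of the sides do not change. The circle of radius $\sqrt2$ carries a whole family of such squares, and we can deform all of them at once, by amounts that depend on the square.

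It will be important to start from a curve which has the same porism but is not a circle. Fix a small $\varepsilon>0$, and introduce a new coordinate $x$ on the circle by
$$
\theta=H(x)=x+\varepsilon\cos2x.
$$
Let $\alpha_0$ be the angle function whose Poncelet map $T_0$ is the shift $x\mapsto x+\pi/2$. Explicitly,
$$
\alpha_0(s)=\frac\pi4-\varepsilon\cos2x\quad\text{at}\quad s=\frac{H(x)+H(x+\pi/2)}2.
$$
Thus $x$ plays the part of the canonical coordinate in \cite{IT}, and every tangent line is a side of a closed quadrilateral.

Let $b$ be the variation that corresponds, as in (\ref{DVplane}), to the form $g=\sin2x\,dx$. The shift changes the sign of $g$, hence $DV(\alpha_0)b=0$.

\begin{theorem} \label{thm:plane}
Let $B$ be a disc in the Euclidean plane, or a disc satisfying (\ref{radius}) in $\Sph^2$ or $\HH^2$. There exist two distinct convex bodies that contain $B$ in their interiors and cut chords of equal length on every line tangent to $B$. They are symmetric about the center of $B$, and their boundaries are $C^\infty$ curves of positive curvature.
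\end{theorem}

The proof occupies the rest of this section. All functions will be $\pi$-periodic, which makes the bodies centrally symmetric. The norms of $e\in\mathcal F$ are those of the 1-form $e\,d\theta$, written in the coordinate $x\in\R/\pi\Z$.

In the plane, the equation $P=0$ has one redundant component. We handle it by a device known from the translated curve theorem \cite{Ru}. Fix a smooth $\pi$-periodic function $\psi\ge0$, not identically zero, supported in the open intervals $0<x<\pi/2$ mod $\pi$. Add a real unknown $c$ to $w$, and replace $P$ by $P-c\psi$. We shall solve the modified equation and then show that $c=0$.

\subsection{Solving the modified equation}

Let us check condition (a) of Lemma \ref{lem:solve}. Let a distribution $\nu$ annihilate the image of $\Lambda_0$. Equations (\ref{coker}) read
$$
\nu(s+\alpha_0)+\nu(s-\alpha_0)=0,\qquad b\,\big(\nu'(s+\alpha_0)-\nu'(s-\alpha_0)\big)=0.
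$$
Differentiating the first one and using the second, we get $b\,\nu'(s-\alpha_0)=0$. In the canonical coordinate, this says that
$$
\nu(x+\pi/2)=-\nu(x),\qquad \sin2x\cdot\nu'(x)=0.
$$
Hence $\nu$ is a multiple of the sign of $\sin2x$. Since $\nu$ also annihilates $\psi$, it is zero. The Hahn--Banach theorem gives (a).

For condition (b), consider the two maps
$$
\sigma_1=T_-^{-1}T_+,\qquad \sigma_2=T_-T_+^{-1}=T_+\sigma_1^{-1}T_+^{-1}.
$$
In the coordinate $x$, they have the form $\id+\eta h$ required in Lemma \ref{lem:stretch}. By (\ref{varT}), the limit of $h$ for $\sigma_1$ is
$$
h_1(x)=\frac{4\sin2x}{\Gamma'(\frac\pi4-\varepsilon\cos2x)\,H'(x)\,H'(x+\frac\pi2)},
$$
and the limit for $\sigma_2$ is
$$
h_2(x)=-h_1\Big(x-\frac\pi2\Big)=\frac{4\sin2x}{\Gamma'(\frac\pi4+\varepsilon\cos2x)\,H'(x)\,H'(x+\frac\pi2)}.
$$

The functions $h_1$ and $h_2$ have no common critical point. Indeed, for small $\varepsilon$, their critical points are close to $\pi/4$ mod $\pi/2$, where $\sin 2x\ne0$. Near these points,
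$$
\Big(\log\frac{h_1}{h_2}\Big)'=-2\varepsilon\sin2x\left(\frac{\Gamma''}{\Gamma'}\Big(\frac\pi4+\varepsilon\cos2x\Big)+\frac{\Gamma''}{\Gamma'}\Big(\frac\pi4-\varepsilon\cos2x\Big)\right)\ne0.
$$
This is where we need $\varepsilon\ne0$.

Choose a finite partition of unity such that, on the support of each of its members $\chi$, one of $h_1',h_2'$, say $h_i'$, is nonzero and of constant sign. Given $e\in\mathcal F$, apply Lemma \ref{lem:stretch} to $\sigma_i$ and $F=\chi e\,d\theta$. Set
$$
g_+=\Phi,\ \ g_-=(\sigma_1)_*\Phi\ \ \text{ if }i=1;\qquad g_+=g_-=(T_+^{-1})_*\Phi\ \ \text{ if }i=2.
$$
Let $\varphi_\pm$ be the variations of $\alpha_\pm$ that correspond to the forms $2\eta g_\pm$. Define $\dot w$ by (\ref{convert}), with $\dot c=0$. By (\ref{DVplane}),
$$
(\Lambda\dot w)\,d\theta=\big(g_++(T_+)_*g_+\big)-\big(g_-+(T_-)_*g_-\big)=\Phi-(\sigma_i)_*\Phi=F-\widetilde F.
$$
Let $Re$ be the sum of these $\dot w$ over the partition. The family $R$ is tame by (\ref{bound}) and the last paragraph of Section \ref{sec:conv}, applied to $\Psi=\eta\Phi$. The error $(e-\Lambda Re)\,d\theta$ is the sum of the forms $\widetilde F$, so (b) follows from (\ref{contr}).

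Lemma \ref{lem:solve} now provides, for small $\eta>0$, a small solution of
\begin{equation} \label{modified}
V(\alpha_+)-V(\alpha_-)=2\eta c\,\psi.
\end{equation}

\subsection{The two segments of the shell} \label{sec:shell}

By (\ref{chord}), the left hand side of (\ref{modified}) is a sum $D_1+D_2$, where $D_1$ is the difference of the forward parts of the two chords, and $D_2$ is that of the backward parts. These are the signed lengths of the two segments in which a tangent line meets the shell between the curves.

The curves cross at the zeros of $b+\beta$. Like $b$, this function has two simple zeros per period. Denote its zeros by $s_j$, and put
$$
\theta_j=s_j-\alpha_\pm(s_j),\qquad \theta_j'=s_j+\alpha_\pm(s_j).
$$
The $\theta_j$ are all the zeros of $D_1$, and the $\theta_j'$ are the zeros of $D_2$. The point $\theta_j$ is close to $x=j\pi/2$, and $\theta'_j$ is close to $x=(j+1)\pi/2$. Since $\psi$ vanishes there, (\ref{modified}) gives $D_1(\theta_j')=0$. Therefore $\theta_j'=\theta_{j+1}$.

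Substitute $\theta=s\mp\alpha(s)$ in the integrals of the forward and the backward parts of the chords. The form $\Gamma(\alpha)\,d\alpha$ is exact, and $\alpha_+=\alpha_-$ at the points $s_j$. Hence
\begin{equation} \label{area}
\int_{\theta_j}^{\theta_{j+1}}D_1\,d\theta=\int_{s_j}^{s_{j+1}}\big(\Gamma(\alpha_+)-\Gamma(\alpha_-)\big)\,ds=\int_{\theta_{j+1}}^{\theta_{j+2}}D_2\,d\theta.
\end{equation}
Call this number $I_j$. Integrating (\ref{modified}) over $[\theta_0,\theta_1]$ and over $[\theta_1,\theta_2]$, we obtain
$$
I_0+I_{-1}=2\eta c\int_{\theta_0}^{\theta_1}\psi\,d\theta,\qquad I_1+I_0=0.
$$
By periodicity, $I_{-1}=I_1$, and so $c=0$. The bodies are distinct because $b+\beta\ne0$. Theorem \ref{thm:plane} is proved. \qed

\begin{remark}
Closed polygons cannot be avoided. If two distinct convex curves have equal tangent chords, then the zero set of $D_1$ is nonempty and invariant under their Poncelet maps. By (\ref{area}), the integral of $D_1$ over a complementary arc changes sign and keeps its nonzero absolute value at each step. Hence the arc returns to itself after an even number of steps. Its endpoint gives a circumscribed polygon, with an even number of sides, inscribed in both curves.
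\end{remark}

\section{In higher dimensions} \label{sec:high}

\subsection{Deforming the ball} \label{sec:ball}

Let $n\ge3$. We use zonal functions on $\Sph^{n-1}$, that is, functions of the polar angle in $[0,\pi]$. The spaces $\mathcal E$ and $\mathcal F$ consist of even zonal functions, so the bodies are centrally symmetric bodies of revolution.

Let $Z_k(\theta)$ be the zonal spherical harmonic of degree $k$ with $Z_k(0)=1$. By the Funk--Hecke formula, $M_tZ_k=Z_k(t)Z_k$. We take
$$
\alpha_0=\alpha_*,\qquad b(s)=Z_2(s)=\frac{n\cos^2s-1}{n-1}.
$$
Since $Z_2(\alpha_*)=0$, Lemma \ref{lem:dual} shows that $DV(\alpha_0)b=0$. Note that
\begin{equation} \label{range}
\pi/4<\alpha_*<\pi/2.
\end{equation}

\begin{theorem} \label{thm:high}
Let $n\ge3$, and let $B$ be a ball in $\R^n$, or a ball satisfying (\ref{radius}) in $\Sph^n$ or $\HH^n$. There exist two distinct convex bodies of revolution that contain $B$ in their interiors and whose sections by each hyperplane tangent to $B$ have equal volumes. They are symmetric about the center of $B$, and their boundaries are $C^\infty$ hypersurfaces with positive principal curvatures.
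\end{theorem}

It suffices to verify the two conditions of Lemma \ref{lem:solve}. No auxiliary unknown is needed this time.

Condition (a) is easy. Let an even zonal distribution $\nu$ satisfy (\ref{coker}), and put $\widetilde\nu=\partial_tM_t\nu$ at $t=\alpha_*$. Then $b\,\widetilde\nu=0$. The function $b$ vanishes to first order on two parallels, so $\widetilde\nu$ is a multiple of the uniform measure on their union. The total mass of $M_t\nu$ does not depend on $t$, hence that of $\widetilde\nu$ is zero, and $\widetilde\nu=0$. Thus, for all $k$,
$$
\langle\nu,Z_k\rangle Z_k(\alpha_*)=\langle\nu,Z_k\rangle Z_k'(\alpha_*)=0.
$$
As a nonzero solution of a second order linear differential equation, $Z_k$ has no double zero in $(0,\pi)$. Therefore $\nu=0$.

For condition (b), we shall show that, at high frequencies, the problem is governed by the Poncelet maps of the meridian sections.

\subsection{Reduction to the meridian circle}

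\subsubsection{Zonal harmonics}

Put $\lambda=(n-2)/2$ and $\kappa=k+\lambda$. We need two classical facts, see \cite{Sz}. The first is the Mehler--Dirichlet formula
\begin{equation} \label{MD}
Z_k(\theta)=\gamma_1(\sin\theta)^{1-2\lambda}\int_0^\theta(\cos x-\cos\theta)^{\lambda-1}\cos\kappa x\,dx.
\end{equation}
The second is the asymptotic formula
\begin{equation} \label{asym}
Z_k(\theta)=\gamma_2(\kappa\sin\theta)^{-\lambda}\,\Re\Big(e^{i(\kappa\theta-\lambda\pi/2)}\big(1+A^0(\kappa,\theta)\big)\Big),
\end{equation}
where $A^0$ and each of its derivatives in $\theta$ are $O(1/\kappa)$, uniformly on compact subsets of $(0,\pi)$. This is the WKB expansion for the equation $y''+(\kappa^2+\lambda(1-\lambda)\sin^{-2}\theta)\,y=0$, satisfied by $y=Z_k\sin^\lambda\theta$. The positive constants $\gamma_1,\gamma_2$ depend only on $n$.

For a zonal function $e$, even or not, define its coefficients and norms by
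$$
\widehat e(k)=\kappa^{2\lambda}\int_0^\pi e\,Z_k\sin^{2\lambda}\theta\,d\theta,\qquad \|e\|_p^2=\sum_{k\ge0}(1+\kappa)^{2p}\,\widehat e(k)^2.
$$
The square of the $L^2$-norm of $Z_k$ is comparable to $\kappa^{-2\lambda}$. Therefore $\|e\|_p$ is equivalent, with constants independent of $p$, to the $L^2$-norm of $\big(1+\sqrt{\lambda^2-\Delta}\big)^{p+\lambda}e$. In particular, $\sup|e|\le C\|e\|_1$. The commutator of this pseudodifferential operator with multiplication by a fixed smooth function $\chi$ has order one less, so
\begin{equation} \label{mult}
\|\chi e\|_p\le C\|e\|_p+C_p\|e\|_{p-1}.
\end{equation}

\subsubsection{Oscillatory integrals}

Let $g$ be a smooth 1-form supported in a fixed interval of length less than $2\pi$. For a function $A(\kappa,x)$, denote by $[g,A]$ the zonal function with the coefficients
$$
\Re\int A(\kappa,x)\,e^{i\kappa x}\,g .
$$
We write $[g]$ for $[g,1]$. Let us call $A$ \emph{small} if, on a fixed neighborhood of the support of $g$,
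$$
\|A(\kappa,\cdot)\|_{C^j}\le C_j\,\kappa^{-1}(1+\|w\|_{j+d})\quad\text{for all }j.
$$

\begin{lemma} \label{lem:osc}
One has $\|[g]\|_p\le C\|g\|_p+C_p\|g\|_{p-1}$. If $A$ is small, then $\|[g,A]\|_p\le C_p\{g\}_p$.
\end{lemma}

\begin{proof}
The functions $e^{i\kappa x}$ are orthogonal on an interval of length $2\pi$. The first claim follows from integration by parts and Bessel's inequality.

For the second, write $g=f\,dx$ and integrate by parts $p-1$ times. It remains to estimate the $\ell^2$-norms of the sequences
$$
\int f^{(p-1-j)}\,\big(\kappa\,\partial_x^jA\big)\,e^{i\kappa x}\,dx,\qquad 0\le j\le p-1.
$$
Cut off $\kappa\,\partial_x^jA$ outside the support of $g$, and expand it in a Fourier series in $x$. Its $m$-th coefficient is at most $C_j(1+m^2)^{-1}(1+\|w\|_{j+d+2})$, uniformly in $\kappa$. Apply Bessel's inequality for each $m$, sum over $m$, and use (\ref{interp}).
\end{proof}

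\subsubsection{The variation of the volume}

Let $\varphi$ be a zonal variation of $\alpha$, supported in a fixed compact subset of $0<s<\pi$. By Lemma \ref{lem:dual}, the coefficients of $DV(\alpha)\varphi$ are
$$
|\Sph^{n-2}|\,\kappa^{2\lambda}\int_0^\pi\varphi(s)\,\Gamma'(\alpha(s))\,Z_k(\alpha(s))\,Z_k(s)\sin^{2\lambda}s\,ds.
$$
Substitute (\ref{asym}) for both harmonics. The result is
$$
\Re\int\varphi\,\mu\,\Big(e^{i\kappa(s-\alpha)}(1+A^1)+e^{i\kappa(s+\alpha)}(e^{-i\lambda\pi}+A^2)\Big)\,ds.
$$
Here $\mu(s,\alpha)$ is smooth and positive, and $A^1(\kappa,s,\alpha)$, $A^2(\kappa,s,\alpha)$ are $O(1/\kappa)$, together with each of their derivatives in $s$ and $\alpha$.

The two phases are the two tangency points of Section \ref{sec:ponc}. Let $g$ be the push-forward of $\varphi\mu\,ds$ by the map $s\mapsto x=s-\alpha(s)$. We obtain an analog of (\ref{DVplane}):
\begin{equation} \label{DVhigh}
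DV(\alpha)\varphi=[g,\,1+A^1_T]+[T_*g,\,e^{-i\lambda\pi}+A^2_T],
\end{equation}
where
$$
A^1_T=A^1\Big(\kappa,\frac{x+Tx}2,\frac{Tx-x}2\Big),\qquad A^2_T=A^2\Big(\kappa,\frac{x+T^{-1}x}2,\frac{x-T^{-1}x}2\Big).
$$
For $T=T_\pm$, we denote these functions by $A^1_\pm$ and $A^2_\pm$. They are small. So are $(A^1_+-A^1_-)/\eta$ and $(A^2_+-A^2_-)/\eta$, because $T_+$ and $T_-$ depend smoothly on $\eta$ and coincide at $\eta=0$.

\subsubsection{Splitting the right hand side}

Let $\sigma=T_-^{-1}T_+$. By (\ref{varT}), this map has the form required in Lemma \ref{lem:stretch}, with $h_0(x)=4b(x+\alpha_*)$. Since $b'(s)$ is a multiple of $\sin2s$, the derivative $h_0'$ is nonzero and of constant sign on each of the intervals
$$
U_1=\Big(-\alpha_*,\frac\pi2-\alpha_*\Big),\qquad U_2=\Big(\frac\pi2-\alpha_*,\pi-\alpha_*\Big).
$$
They correspond to $0<s<\pi/2$ and $\pi/2<s<\pi$, so (\ref{DVhigh}) applies on their compact subsets.

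These two intervals suffice to represent all functions, including those supported near the poles. Denote by $e^*$ the mirror image of a zonal function: $e^*(\theta)=e(\pi-\theta)$.

\begin{lemma} \label{lem:split}
Every $e\in\mathcal F$ can be written as
$$
e=[F_1+F_2]+[F_1+F_2]^*+e_0,
$$
where $F_1,F_2,e_0$ depend linearly on $e$, the 1-form $F_i$ is supported in a fixed compact subset of $U_i$, and
$$
\|F_i\|_0\le C\|e\|_0,\qquad \|F_i\|_p\le C\|e\|_p+C_p\|e\|_{p-1},\qquad \|e_0\|_p\le C_p\|e\|_1.
$$
\end{lemma}

\begin{proof}
By (\ref{range}), we can fix $\pi/2<\theta_1<\theta_2<\pi-\alpha_*$. Choose a smooth zonal function $\chi$, supported in $\theta\le\theta_1$, with $\chi+\chi^*=1$. Put $e_1=\chi e$, so that $e=e_1+e_1^*$, and let
$$
f(x)=\frac1\pi\sum_{k\ge0}\widehat e_1(k)\cos\kappa x.
$$
This is a smooth even function with $f(x+2\pi)=(-1)^nf(x)$, and
\begin{equation} \label{coef}
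\widehat e_1(k)=\int_{-\pi}^\pi f(x)\cos\kappa x\,dx.
\end{equation}
Its Sobolev norms on $\R/4\pi\Z$ are at most $C\|e_1\|_p$, and these are estimated by (\ref{mult}).

We claim that, for $\theta_2\le|x|\le\pi$, each derivative of $f$ is bounded by a multiple of $\sup|e|$. Indeed, by (\ref{MD}),
$$
\widehat e_1(k)=\kappa^{2\lambda}\int_0^\pi f_1(x)\cos\kappa x\,dx,\qquad
f_1(x)=\gamma_1\int_x^\pi e_1(\theta)(\cos x-\cos\theta)^{\lambda-1}\sin\theta\,d\theta.
$$
The function $f_1$ is bounded by $C\sup|e|$ and vanishes for $x\ge\theta_1$. Extend it with the same symmetries as $f$, and let $|D|$ be the Fourier multiplier by the absolute value of the frequency. Then $f$ differs from $\frac12|D|^{2\lambda}f_1$ by a trigonometric polynomial of degree less than $\lambda$, whose coefficients are bounded by $C\sup|e|$. The kernel of $|D|^{2\lambda}$ is smooth off the diagonal, and the claim follows.

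Next, for every $x\in[-\theta_2,\theta_2]$, at least one of the points $\pm x$ lies in $U_1\cup U_2$. The point $|x|$ does, unless it equals $\pi/2-\alpha_*$; in that case $-|x|\in U_1$, since $\alpha_*>\pi/4$. Hence there are smooth functions $\chi_i$, compactly supported in $U_i$, such that the even part $\zeta$ of $\chi_1+\chi_2$ equals $1$ on $[-\theta_2,\theta_2]$.

Set $F_i=\chi_if\,dx$. Since $f$ is even, (\ref{coef}) shows that the coefficients of $e_1-[F_1+F_2]$ are
$$
\int_{-\pi}^\pi(1-\zeta)\,f\cos\kappa x\,dx.
$$
The function $\zeta$ vanishes near $\pm\pi$, so integration by parts produces no boundary terms. By the claim, these coefficients are at most $C_j\,\kappa^{-j}\sup|e|$ for every $j$. Adding the mirror image, we obtain $e_0$ and its estimate.
\end{proof}

\subsection{End of the proof}

Let $e\in\mathcal F$, and let $F$ be one of the forms $F_1,F_2$ of Lemma \ref{lem:split}. Apply Lemma \ref{lem:stretch} to $\sigma$ and $F$, with a neighborhood $U$ whose closure lies in the corresponding interval $U_i$.

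Let $\varphi_+$ and $\varphi_-$ be the variations of $\alpha_+$ and $\alpha_-$ that correspond in (\ref{DVhigh}) to the forms $2\eta\Phi$ and $2\eta\sigma_*\Phi$. They vanish near the poles, so they are smooth zonal functions. Define $\dot w$ by (\ref{convert}).

Since $T_-\sigma=T_+$, the leading parts of the second terms in (\ref{DVhigh}) cancel, as they did in the plane. Using (\ref{tele}), we get
\begin{align*}
\Lambda\dot w={}&[F]-[\widetilde F]+[F-\widetilde F,\,A^1_+]\\
&+\Big[\sigma_*(\eta\Phi),\,\frac{A^1_+-A^1_-}\eta\Big]+\Big[(T_+)_*(\eta\Phi),\,\frac{A^2_+-A^2_-}\eta\Big].
\end{align*}
The last three terms have small amplitudes. By Lemma \ref{lem:osc} and (\ref{bound}), their norms $\|\cdot\|_p$ are at most $C_p\{F\}_p$. The term $[\widetilde F]$ is estimated by Lemma \ref{lem:osc} and (\ref{contr}). Therefore
\begin{equation} \label{final}
\|[F]-\Lambda\dot w\|_p\le Cq^p\|F\|_p+C_p\{F\}_p.
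\end{equation}

Let $Re$ be the sum of the two variations $\dot w$ constructed from $F_1$ and $F_2$, and of their mirror images. Then $Re\in\mathcal E$, and the family $R$ is tame by (\ref{bound}) and the last paragraph of Section \ref{sec:conv}. The functions $\alpha_\pm$ are even, so $\Lambda$ commutes with the mirror reflection. Now (\ref{final}) and Lemma \ref{lem:split} give
$$
\|e-\Lambda Re\|_p\le Cq^p\|e\|_p+C_p\{e\}_p,
$$
which is condition (b).

By Lemma \ref{lem:solve}, for small $\eta>0$ there is a smooth, $C^2$-small $w$ with $V(\alpha_+)=V(\alpha_-)$. The two bodies are $C^2$-close to a ball, hence convex with positive principal curvatures. They are distinct because $b+\beta\ne0$. Theorem \ref{thm:high} is proved. \qed

\subsection{Concluding remarks}

The construction changes both bodies, and it does not decide whether, for $n\ge3$, one of them can be a ball concentric with $B$. It relies on partitions of unity, so it gives no real-analytic examples. In the hyperbolic space, the bound (\ref{radius}) comes from our use of quadrilaterals and of the second harmonic. For larger balls, one would have to start from longer Poncelet polygons and higher harmonics; we have not carried this out.

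\end{document}
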